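# Chow–Künneth decompositions for threefolds not of general type and for families of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complex projective threefold of Kodaira dimension less than three has a self-dual Chow–Künneth decomposition satisfying Murre's conjectures (B) and (D). As an application, we construct a Chow–Künneth decomposition for every uniruled fourfold whose rational quotient is not a threefold of general type. We also prove the existence of the motivic decomposition conjectured by Corti and Hanamura for every projective morphism with smooth source and fibers of dimension at most two, over a base of any dimension.

## 1. Introduction

Murre's conjectures [Mu2] describe how the Chow groups of a variety should be governed by its cohomology. Taken together, they are equivalent to the existence of the Bloch–Beilinson filtration [J2]. The first one asks, for a smooth projective variety $X$ of dimension $d$, for a decomposition
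$$\Delta_X=\pi_0+\dots+\pi_{2d}\quad\text{in } \mathrm{CH}^d(X\times X)_{\mathbb Q}$$
into orthogonal idempotents lifting the Künneth components. Such a *Chow–Künneth decomposition* exists for curves, surfaces [Mu1] and abelian varieties [DM]. The first open case is that of threefolds.

For a threefold, the whole difficulty lies in the transcendental part of $H^2$, which is detected by holomorphic $2$-forms. Tankeev [T1] proved the Lefschetz standard conjecture for complex threefolds of Kodaira dimension $\kappa<3$, so their Künneth components are algebraic. Passing from homological to rational equivalence meets three obstacles.

1. Idempotents would lift if homologically trivial correspondences were nilpotent. This nilpotence is an open conjecture, already for surfaces.
2. The Iitaka fibration is only a rational map, and there is little control on the singular fibers of a model.
3. On an elliptic threefold, the $2$-forms need not be spanned by forms from the base and products of $1$-forms.

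We deal with them as follows.

1. We never lift the transcendental projector from cohomology. We build it from rational maps, finite group actions and Murre's projectors for surfaces.
2. We show that this projector can be constructed among birational motives, where only the generic fiber matters.
3. For a non-isotrivial elliptic threefold, the missing forms come, after a finite base change, from a second surface. It is an elliptic surface over a cover of the $j$-line.

This gives our main result.

**Theorem 1.1.** *Every smooth complex projective threefold which is not of general type has a Chow–Künneth decomposition. It can be chosen so that $\pi_{6-i}={}^t\pi_i$ and so that Murre's conjectures* (B) *and* (D) *hold.*

Here is an application in dimension four.

**Theorem 1.2.** *Let $X$ be a uniruled smooth complex projective fourfold whose maximal rationally connected (MRC) quotient is not a threefold of general type. Then $X$ has a Chow–Künneth decomposition satisfying* (B) *and* (D).

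Corti and Hanamura [CH] proposed a relative version of Murre's problem, in which the decomposition theorem replaces the Künneth decomposition. We prove the relative analogue of Murre's theorem on surfaces.

**Theorem 1.3.** *Let $f:X\to S$ be a surjective projective morphism of complex quasi-projective varieties, with $X$ smooth and connected. Suppose that all fibers have dimension at most two. Then $Rf_*\mathbb Q$ has a decomposition by perverse degrees and supports which is induced by orthogonal idempotents of $\mathrm{CH}_{\dim X}(X\times_SX)_{\mathbb Q}$ summing to the diagonal.*

A few words on the scope of these statements. Theorem 1.3 assumes nothing about the dimension or the singularities of $S$, the flatness of $f$, or the shape of the singular fibers. The proof of Theorem 1.1 also covers some threefolds of general type (Remark 7.2), but not all of them. We prove no uniqueness statement, and in particular we do not prove Murre's conjecture (C).

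Several cases were known. Del Angel and Müller-Stach treated uniruled threefolds [AM1], and threefolds fibered in curves under a cohomological hypothesis which rules out obstacle (3) [AM2]. Gordon and Murre treated elliptic modular threefolds [GM], Saito threefolds without $2$-forms [Sa2], and Tankeev non-isotrivial one-parameter families of K3 surfaces [T2]. The closest earlier work is that of Müller-Stach and Saito [MS]. They construct relative decompositions when $\dim X=3$, and deduce absolute ones under additional conditions. Relative decompositions were also known for semismall maps [dCM] and for certain quadric bundles [CDN]. For fourfolds, Vial treated fibrations over a surface whose fibers have trivial $\mathrm{CH}_0$, and he studied flat quadric fibrations [V1, V2]. The main new case of Theorem 1.2 is that of a merely rational fibration over a threefold.

### Organization of the paper

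Section 2 fixes conventions and Section 3 gives the precise statements. Section 4 contains vanishing results for the pieces of the motive of a surface. In Section 5 we reduce Theorem 1.1 to a property of the birational motive. We check this property for fibrations in Section 6 and in Kodaira dimension zero in Section 7, where the proof is completed. Section 8 concerns fourfolds. Section 9 proves Theorem 1.3 and is independent of Sections 4–8.

## 2. Conventions

1. **Varieties.** The ground field is $\mathbb C$ unless another one is specified. Curves, surfaces, threefolds and fourfolds are smooth and projective. Auxiliary curves and surfaces may be disconnected. A *model* of a variety over a function field is a smooth complex projective variety with the same field of rational functions.

2. **Coefficients.** Chow groups and singular cohomology have rational coefficients.

3. **Motives.** We use contravariant Chow motives [Sch]. The Lefschetz motive is $\mathbb L$. We write $M\mathbb L^a$ for $M\otimes\mathbb L^{\otimes a}$ and put $\mathrm{CH}^j(M)=\operatorname{Hom}(\mathbb L^j,M)$. A motive is *effective* if it is a direct summand of some $\mathfrak h(Z)$.

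4. **Divisors.** Let $M$ be effective. Then $\mathrm{CH}^0(M)\to H^0(M)$ is injective. If $H^1(M)=0$, then $\mathrm{CH}^1(M)\to H^2(M)$ is injective as well, because a correspondence killing $H^1$ kills $\operatorname{Pic}^0\otimes\mathbb Q$.

5. **Surfaces.** Every $\mathfrak h(Z)$ has a direct summand $\mathfrak h^1(Z)$ realizing $H^1(Z)$, which is also a summand of $\mathfrak h^1(C)$ for a curve $C$ [Mu1, Sch]. For a surface $S$ one has [KMP]
$$\mathfrak h(S)\cong\big(\mathfrak h^0\oplus\mathfrak h^1\oplus t(S)\big)\oplus\big(\mathbb L^{\oplus\rho}\oplus\mathfrak h^1\mathbb L\oplus\mathfrak h^0\mathbb L^2\big).\tag{2.1}$$
The motive $t(S)$ realizes the transcendental part of $H^2(S)$, and $t(S)^\vee\cong t(S)\mathbb L^{-2}$. All this holds over any field of characteristic zero, with $\mathbb L^{\oplus\rho}$ replaced by a twisted Artin motive.

6. **Abelian varieties.** The motive of an abelian variety has a decomposition $\bigoplus\mathfrak h^i(A)$ which is preserved by homomorphisms. Multiplication by $n$ acts on $\mathfrak h^i(A)$ as $n^i$, and $\mathfrak h^i(A)$ is a summand of $\mathfrak h^1(A)^{\otimes i}$ [DM, Kü].

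7. **Classification.** A threefold with $\kappa=-\infty$ is uniruled. A threefold with $\kappa=0$ is birational to a projective variety with terminal singularities and torsion canonical class [Mo, Ko1].

## 3. Statement of the main results

**Definition 3.1.** A *Murre decomposition* of an effective motive $M$ is a decomposition $M=\bigoplus_iM^i$ such that:

- (A) the cohomology of $M^i$ is concentrated in degree $i$;
- (B) $\mathrm{CH}^j(M^i)=0$ unless $j\le i\le 2j$;
- (D) the cycle class map is injective on $\mathrm{CH}^j(M^{2j})$.

For $M=\mathfrak h(X)$ these are Murre's conjectures with the same labels. The decomposition is then called *self-dual* if $\pi_{2\dim X-i}={}^t\pi_i$. Notice that a Murre decomposition of $M$ gives one of $M\mathbb L$.

**Theorem 3.2.** *Let $X$ be a threefold. Assume one of the following:*

1. *$\kappa(X)<3$.*
2. *There is a dominant rational map from $X$ to a curve such that every holomorphic $2$-form on $X$ vanishes on the general fiber.*

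*Then $\mathfrak h(X)$ has a self-dual Murre decomposition. For $i\neq3$, its component of degree $i$ is a Tate twist of a direct summand of the motive of a surface.*

This contains Theorem 1.1 and is proved in Section 7.

Now let $f:X\to S$ be a surjective projective morphism of quasi-projective varieties, with $X$ smooth and connected of dimension $n$. The decomposition theorem gives a non-canonical isomorphism
$$Rf_*\mathbb Q[n]\cong\bigoplus_{i,Z}P^i_Z[-i].\tag{3.1}$$
Here $Z$ runs over the irreducible closed subsets of $S$, and $P^i_Z$ is the summand with strict support $Z$ of the $i$-th perverse cohomology sheaf. The group $\mathrm{CH}_n(X\times_SX)$ is an algebra under composition, and it acts on $Rf_*\mathbb Q$ [CH]. It therefore acts on each $P^i_Z$.

**Definition 3.3.** A *motivic decomposition* of $f$ is a finite family of orthogonal idempotents $\pi_{i,Z}\in\mathrm{CH}_n(X\times_SX)$ summing to the diagonal, such that $\pi_{i,Z}$ acts as the identity on $P^i_Z$ and as zero on all the other $P^j_{Z'}$.

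**Theorem 3.4.** *Assume that:*

1. *The generic fiber of $f$ has a Chow–Künneth decomposition over $\mathbb C(S)$.*
2. *For every closed subset $T\subsetneq S$ one has $\dim(X_T\times_TX_T)\le n+1$, where $X_T=f^{-1}(T)$.*

*Then $f$ has a motivic decomposition.*

If the fibers have dimension at most two, then (1) holds by Murre's theorem. Also (2) holds, since $\dim(X_T\times_TX_T)\le\dim X_T+2\le n+1$. So Theorem 1.3 is a special case.

## 4. Elementary motives

In this section we collect the vanishing results which will make our projectors orthogonal. They are of a well-known kind, compare [KMP].

**Definition 4.1.** Let $N_0$, $N_1$, $N_2$ stand for motives of the form $\mathbf 1$, $\mathfrak h^1(C)$, $t(S)$ respectively, with $C$ a curve and $S$ a surface. A motive is *elementary of weight $w$* if it is a direct summand of a finite sum of motives $N_i\mathbb L^a$ with $a\ge0$ and $i+2a=w$.

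**Lemma 4.2.**

1. *If $N$ and $N'$ are elementary of weights $w<w'$, then $\operatorname{Hom}(N,N')=0$.*
2. *If $M$ is effective, then $\operatorname{Hom}(N_i,M\mathbb L)=0$ for $i=0,1,2$.*
3. *The grading by weight of a finite sum of elementary motives is a Murre decomposition.*
4. *A direct summand of such a sum is again isomorphic to such a sum.*

*Proof.* We use throughout that $N_i^\vee\cong N_i\mathbb L^{-i}$.

(1) We have $\operatorname{Hom}(N_i\mathbb L^a,N_j\mathbb L^b)=\mathrm{CH}^c(N_i\otimes N_j)$ with $c=i+a-b$. The inequality $i+2a<j+2b$ reads $2c<i+j$, so $c\le1$. The motive $N_i\otimes N_j$ is effective and has cohomology only in degree $i+j>2c$. By Convention 4 the group vanishes.

(2) This group is $\mathrm{CH}^{i-1}(N_i\otimes M)$. It vanishes trivially for $i=0$, and for $i=1$ because $H^0(N_1\otimes M)=0$. For $i=2$ we have $H^1(N_2\otimes M)=0$, while $H^2(N_2\otimes M)=H^2(N_2)\otimes H^0(M)$ contains no nonzero Hodge class.

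(3) By Convention 4 and for dimension reasons, $\mathrm{CH}^m(N_i)=0$ unless $m=i$. So $\mathrm{CH}^j(N_i\mathbb L^a)=0$ unless $j=a+i$. In that case $j\le i+2a\le2j$. The second inequality is an equality only for $i=0$, where (D) is clear.

(4) By (1), endomorphisms of the sum are triangular with respect to the weight. The diagonal part $e_0$ of an idempotent $e$ is thus an idempotent, congruent to $e$ modulo a nilpotent ideal. The element $u=ee_0+(1-e)(1-e_0)$ is invertible and satisfies $eu=ue_0$. Hence $e$ and $e_0$ have isomorphic images. ∎

## 5. Birational motives: from 2-forms to projectors

The goal of this section is Proposition 5.5, which reduces Theorem 3.2 to a birational statement.

Let $k$ be a field of characteristic zero. Divide the category of effective Chow motives over $k$ by the ideal of morphisms factoring through some $M\mathbb L$ with $M$ effective, and take the pseudo-abelian envelope. The result is the tensor category $\mathcal M^\circ(k)$ of *birational motives*. We write $M^\circ$ for the image of $M$, and $\mathfrak h^\circ(X)$ for that of $\mathfrak h(X)$. Kahn and Sujatha [KS] prove that, for $Y$ connected,
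$$\operatorname{Hom}\big(\mathfrak h^\circ(X),\mathfrak h^\circ(Y)\big)=\mathrm{CH}_0(X_{k(Y)}),\tag{5.1}$$
and that dominant rational maps $g$ induce morphisms $g^*$ functorially. We need three standard consequences.

- **(a)** For $g$ dominant, $g^*$ is a split monomorphism. To obtain a retraction, resolve $g$, restrict to a smooth multisection, push forward and divide by the degree.
- **(b)** If $k(X')/k(X)$ is Galois with group $G$, then $\mathfrak h^\circ(X)=\mathfrak h^\circ(X')^G$. Indeed $g_*g^*=|G|$ and $g^*g_*=\sum_{\sigma\in G}\sigma^*$, as one checks at the generic point.
- **(c)** The functor $H^{p,0}$ of regular $p$-forms factors through $\mathcal M^\circ(k)$. Under (5.1), a closed point $W$ acts by $\omega\mapsto\operatorname{tr}_{k(W)/k(Y)}(\omega|_W)$.

Let $K$ be finitely generated over $\mathbb C$. By Kahn [Kah, Théorème 2], extension of scalars has an adjoint
$$\Phi:\mathcal M^\circ(K)\longrightarrow\mathcal M^\circ(\mathbb C).$$
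It is a right adjoint in our contravariant convention, and (5.1) describes it explicitly. It sends $\mathfrak h^\circ(Y)$ to $\mathfrak h^\circ(\mathcal Y)$, where $\mathcal Y$ is a model with generic fiber $Y$. On morphisms it is the push-forward $\mathrm{CH}_0(Y_{K(Y')})\to\mathrm{CH}_0(\mathcal Y_{K(Y')})$.

**Lemma 5.1.** *Let $f:X\to B$ be a surjective morphism of connected smooth projective varieties, and put $K=\mathbb C(B)$.*

1. *If the geometric generic fiber is rationally connected, then $f^*:\mathfrak h^\circ(B)\to\mathfrak h^\circ(X)$ is an isomorphism.*
2. *If the generic fiber is birational to a torsor under an abelian variety $A/K$, then $\mathfrak h^\circ(X)$ is isomorphic to the birational motive of a model of $A$.*

*Proof.* In case (1), the generic fiber has $\mathrm{CH}_0=\mathbb Q$ over every extension of $K$. Its birational motive is therefore $\mathbf 1$.

In case (2), the class of the torsor is killed by some $n>0$. So the torsor has a $K$-morphism to $A$ which, over a finite Galois extension, is multiplication by $n$ followed by a translation. Over that extension it induces an isomorphism of motives, by Convention 6. The inverse is Galois invariant, so it descends to $K$.

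In both cases we conclude by applying $\Phi$. ∎

**Definition 5.2.** An object of $\mathcal M^\circ(\mathbb C)$ is *of surface type* if it is a direct summand of $\mathfrak h^\circ(S)$ for a surface $S$. It is *admissible* if it is isomorphic to $N\oplus M'$ with $N$ of surface type and $H^{2,0}(M')=0$.

Objects of surface type are stable under finite sums and direct summands. They include $\mathfrak h^\circ(C)=\mathfrak h^\circ(C\times\mathbb P^1)$ for a curve $C$, and tensor products of two such objects.

**Lemma 5.3.** *Let $Z$ be a curve or a surface. Write $\mathfrak h^\circ(Z)=N^0\oplus N^1\oplus N^2$, where the summands are the images of $\mathfrak h^0(Z)$, $\mathfrak h^1(Z)$ and $t(Z)$, with $t(Z)=0$ for a curve.*

1. *Every direct summand of $\mathfrak h^\circ(Z)$ is isomorphic to $t^\circ\oplus N'$, where $t$ is a summand of the Chow motive $t(Z)$ and $H^{2,0}(N')=0$.*
2. *If a finite group acts on $\mathfrak h^\circ(Z)$, there is a stable decomposition into three summands isomorphic to $N^0$, $N^1$, $N^2$.*

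*Proof.* We have $\operatorname{Hom}(N^i,N^j)=0$ for $i<j$. As in Lemma 4.2(4), every idempotent is conjugate to a diagonal one. Moreover $\operatorname{End}(N^2)=\operatorname{End}(t(Z))$ by Lemma 4.2(2). This proves (1).

For (2), the summands $N^0\subset N^0\oplus N^1$ are preserved by all endomorphisms. Averaging retractions onto them gives stable complements. ∎

**Lemma 5.4.** *Let a finite group $G$ act on birational motives $N$ and $M$, with $N$ of surface type. Suppose that there is an equivariant split monomorphism $N\to M$ which is surjective on $H^{2,0}$. Then $M^G$ is admissible.*

*Proof.* Averaging a retraction gives a stable decomposition $M=N\oplus M'$ with $H^{2,0}(M')=0$. Now take invariants. ∎

**Proposition 5.5.** *Let $X$ be a threefold such that $\mathfrak h^\circ(X)$ is admissible. Then the conclusion of Theorem 3.2 holds for $X$.*

*Proof.* By Lemma 5.3(1), there is a summand $t$ of some $t(S)$ such that $t^\circ$ is a direct summand of $\mathfrak h^\circ(X)$ carrying all the $2$-forms. Lift the inclusion and the projection to morphisms of Chow motives
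$$t\longrightarrow\mathfrak h(X)\longrightarrow t.$$
Their composite differs from the identity by a morphism factoring through some $M\mathbb L$. By Lemma 4.2(2), it *is* the identity.

The sub-Hodge structure $H^2(t)\subset H^2(X)$ contains $H^{2,0}(X)$ and no nonzero Hodge class. Hence
$$H^2(X)=H^2(t)\oplus\mathrm{NS}(X)_{\mathbb Q}.$$
A basis of $\mathrm{NS}(X)_{\mathbb Q}$ and a dual family of $1$-cycles make $\mathbb L^{\oplus\rho}$ a direct summand of $\mathfrak h(X)$. Put
$$N=\mathbf 1\oplus\mathfrak h^1(X)\oplus t\oplus\mathbb L^{\oplus\rho},$$
and let $a:N\to\mathfrak h(X)$ be the sum of the four inclusions. By Lemma 4.2(1) and (2), there is no nonzero morphism from one of the four terms to a later one. So composing $a$ with the four projections gives a triangular matrix with identities on the diagonal. Thus $a$ has a retraction $b$. In cohomology, $a$ is an isomorphism onto $H^{\le2}(X)$.

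Consider the duality $M^\dagger=M^\vee\mathbb L^3$. We have $\mathfrak h(X)^\dagger=\mathfrak h(X)$, and $\dagger$ acts on its endomorphisms by transposition. The motive $N^\dagger$ is a sum of elementary motives of weights $4$, $5$ and $6$. So $a^\dagger a=0$ by Lemma 4.2(1). Set
$$c=bb^\dagger,\qquad b'=b-\tfrac12\,ca^\dagger.$$
Then $b'a=1$. Since $c^\dagger=c$ and $a^\dagger b^\dagger=1$, we also get
$$b'b'^\dagger=\big(b-\tfrac12ca^\dagger\big)\big(b^\dagger-\tfrac12ac\big)=c-\tfrac12c-\tfrac12c=0.$$

For $i=0,1,2$, let $e_i$ be the projector of $N$ onto its part of weight $i$. Define
$$\pi_i=ae_ib',\qquad\pi_{6-i}={}^t\pi_i=b'^\dagger e_i^\dagger a^\dagger.$$
The relations $b'a=1$, $a^\dagger a=0$ and $b'b'^\dagger=0$ show that these are six orthogonal idempotents. They lift the corresponding Künneth projectors. Their images are elementary, so they satisfy (B) and (D), and they have the form stated in Theorem 3.2.

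Let $\pi_3$ be the complementary idempotent. It is equal to its transpose. Its image has cohomology only in degree $3$, so its $\mathrm{CH}^0$ and $\mathrm{CH}^1$ vanish by Convention 4. Only $\mathrm{CH}^2$ and $\mathrm{CH}^3$ remain, as (B) requires. ∎

## 6. Fibrations with fibers of Kodaira dimension zero

We now prove admissibility for the fibrations produced by the classification. The isotrivial ones reduce to the following lemma.

**Lemma 6.1.** *The birational motive $\mathfrak h^\circ(X')^G$ is admissible in each of the following cases.*

1. *$X'=Z\times C$ is the product of a surface and a curve, and the finite group $G$ acts diagonally, by birational maps of each factor.*
2. *$X'$ is an abelian threefold, and $G$ is a finite group of automorphisms of the underlying variety.*

*Proof.* (1) Lemma 5.3(2) gives a stable decomposition
$$\mathfrak h^\circ(X')=\bigoplus_{i,j}N^i(Z)\otimes N^j(C).$$
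All terms are of surface type, except possibly $N^2(Z)\otimes N^1(C)$, which carries no $2$-form. Apply Lemma 5.4.

(2) The translation parts of the elements of $G$ form a cocycle, whose class is killed by $|G|$. Since $X'(\mathbb C)$ is divisible, we may move the origin so that the cocycle itself is killed by $|G|$. A translation $\tau$ by an $n$-torsion point acts trivially on $\mathfrak h(X')$, because $\tau^*[n]^*=[n]^*$ and $[n]^*$ is invertible. So $G$ preserves $\mathfrak h^2(X')$. This motive is a summand of $\mathfrak h^1(X')^{\otimes2}$, hence is of surface type. Apply Lemma 5.4 again. ∎

### 6.1. Curves of genus one

**Proposition 6.2.** *Let $X$ be a threefold with a morphism onto a surface whose generic fiber is a geometrically connected curve of genus one. Then $\mathfrak h^\circ(X)$ is admissible.*

*Proof.* Let $K$ be the function field of the base. By Lemma 5.1(2), we may assume that the generic fiber is an elliptic curve $E$. Let $j\in K$ be its invariant, and choose an elliptic curve $E_0$ over $\mathbb C(j)$ with the same invariant. There is a finite Galois extension $K'/K$, with group $G$, such that $E\otimes K'\cong E_0\otimes K'$.

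Let $X'$ be a model of this curve, and let $S'$ be a surface with function field $K'$. Then $\mathfrak h^\circ(X)=\mathfrak h^\circ(X')^G$. An element $\sigma\in G$ acts on $E_0\otimes K'$ as $u_\sigma\otimes\sigma$, where $u_\sigma$ is an automorphism fixing the origin.

If $j$ is constant, the $u_\sigma$ are defined over $\mathbb C$. So $G$ acts diagonally on $S'\times E_0$, and Lemma 6.1(1) applies.

Suppose that $j$ is not constant. Then $u_\sigma=\pm1$. Let $F$ be the algebraic closure of $\mathbb C(j)$ in $K'$. It is stable under $G$, and it is the function field of a curve $B$. Let $Y$ be a model of $E_0\otimes F$, so that $Y$ is an elliptic surface over $B$. We have dominant rational maps
$$q:X'\dashrightarrow S',\qquad p:X'\dashrightarrow Y.$$
They are equivariant for $G$ and for the inversion $\iota$ of $E_0$, which commutes with $G$. Denote by $\pm$ the eigenspaces of $\iota$.

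The quotient $X'/\iota$ is birational to $S'\times\mathbb P^1$. Hence $q^*$ identifies $\mathfrak h^\circ(S')$ with $\mathfrak h^\circ(X')^+$. By (a), the map $p^*:\mathfrak h^\circ(Y)^-\to\mathfrak h^\circ(X')^-$ is a split monomorphism. We may thus apply Lemma 5.4 to
$$N=\mathfrak h^\circ(S')\oplus\mathfrak h^\circ(Y)^-,$$
once we have proved the following claim.

*Claim. Every holomorphic $2$-form $\omega$ on $X'$ with $\iota^*\omega=-\omega$ is the pull-back of a holomorphic $2$-form on $Y$.*

Near a general point of $S'$, choose analytic coordinates $(u,v)$ such that $u$ is a coordinate on $B$. Over this neighborhood, the family has fibers $\mathbb C/(\mathbb Z+\tau(u)\mathbb Z)$, with $\tau$ non-constant. Let $z$ be the coordinate on $\mathbb C$, and write
$$\omega=(P\,du+Q\,dv)\wedge dz+R\,du\wedge dv.$$
This form is invariant under $z\mapsto z+1$ and $z\mapsto z+\tau(u)$. So $P$ and $Q$ are doubly periodic, hence independent of $z$. Moreover
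$$R(z+1)=R(z),\qquad R(z+\tau)=R(z)+\tau'Q.$$
Thus $\partial R/\partial z$ is doubly periodic, so $R$ is affine in $z$. Being periodic, $R$ is independent of $z$. Therefore $\tau'Q=0$, that is, $Q=0$. The condition $\iota^*\omega=-\omega$ gives $R=0$. Finally $\omega$ is closed, as $X'$ is projective, so $\partial P/\partial v=0$. We have shown that
$$\omega=P(u)\,du\wedge dz.$$

A short Weierstrass equation for $E_0$ gives a rational form $\omega_0=dj\wedge dx/y$ on $Y$. Locally it is also a function of $u$ times $du\wedge dz$. So $\omega=\varphi\,p^*\omega_0$, where $\varphi$ is a rational function on $X'$ with $d\varphi\wedge dj=0$. Hence $\varphi$ is algebraic over $\mathbb C(j)$. Since $F$ is algebraically closed in $\mathbb C(X')$, we get $\varphi\in F$.

Thus $\omega=p^*(\varphi\omega_0)$. Restricting $\omega$ to a smooth multisection of a resolution of $p$ and taking the trace shows that $\varphi\omega_0$ is holomorphic. ∎

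### 6.2. Surfaces

Case (1) of the next proposition is close to the criteria of [Sa2, MS]. The surface motive which appears in its proof is a form of Kahn's Tate–Shafarevich motive [Kah].

**Proposition 6.3.** *Let $f:X\to C$ be a morphism from a threefold onto a curve, with connected fibers. Then $\mathfrak h^\circ(X)$ is admissible in each of the following cases.*

1. *Every holomorphic $2$-form on $X$ vanishes on the general fiber.*
2. *The general fiber has Kodaira dimension zero.*

*Proof.* Put $K=\mathbb C(C)$, and let $X_\eta$ be the generic fiber.

(1) By (2.1) over $K$, we have $\mathfrak h^\circ(X_\eta)=(\mathbf 1\oplus\mathfrak h^1(X_\eta))^\circ\oplus t(X_\eta)^\circ$. The first term is a summand of the motive of a curve over $K$, so its image under $\Phi$ is of surface type. Let $\pi$ be the projector onto the second term. It is enough to show that $\Phi(\pi)$ kills every holomorphic $2$-form $\omega$ on $X$.

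Fix a non-constant $s\in K$. Along $X_\eta$ there is an exact sequence
$$0\longrightarrow\Omega^1_{X_\eta/K}\xrightarrow{\;ds\wedge\;}\Omega^2_{X}|_{X_\eta}\longrightarrow\Omega^2_{X_\eta/K}\longrightarrow0.$$
By assumption, $\omega=ds\wedge\alpha$ with $\alpha\in H^0(X_\eta,\Omega^1_{X_\eta/K})$.

The projector $\pi$ is a combination of closed points $W$ of $X_\eta\otimes_KK(X_\eta)$, and $\Phi(\pi)$ is represented by the same points. The two pull-backs of $s$ to $W$ agree. Hence
$$\operatorname{tr}(\omega|_W)=ds\wedge\operatorname{tr}(\alpha|_W).$$
By (c), this gives $\Phi(\pi)(\omega)=ds\wedge\pi(\alpha)$. This is zero, because $t(X_\eta)$ has no cohomology in degree one.

(2) By (1), we may assume that some holomorphic $2$-form $\omega$ is nonzero on the general fiber. The minimal model $F_\eta$ of $X_\eta$ is then geometrically a K3 or an abelian surface. Spread it out to a smooth projective family $\mathcal F\to U$ over a dense open subset of $C$.

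The form $\omega$ defines a closed holomorphic form on $\mathcal F$. So the classes $[\omega|_{F_s}]\in H^2(F_s,\mathbb C)$ form a flat section. After shrinking $U$, they span $H^{2,0}(F_s)$ for all $s$. The period map is therefore locally constant.

As the canonical bundle of $F_s$ is trivial, the map $H^1(T_{F_s})\to\operatorname{Hom}(H^{2,0},H^{1,1})$ is injective. So the Kodaira–Spencer map vanishes identically, and all fibers are isomorphic to one surface $Z$. The scheme $\operatorname{Isom}_U(\mathcal F,Z\times U)$ is a countable union of schemes of finite type and maps onto $U$. One of them must dominate $U$. Thus $F_\eta\otimes K'\cong Z\otimes K'$ for a finite Galois extension $K'/K$, with group $G$.

If $Z$ is a K3 surface, its automorphism scheme is discrete. So $G$ acts diagonally on $Z\times C'$, where $C'$ is the curve with function field $K'$.

If $Z$ is abelian, we first replace $F_\eta$ by its Albanese variety, using Lemma 5.1(2). We may then choose the isomorphism with $Z\otimes K'$ to respect origins. The automorphisms of $Z\otimes K'$ fixing the origin are defined over $\mathbb C$, so the action is again diagonal.

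In both cases Lemma 6.1(1) applies. ∎

## 7. Kodaira dimension zero and the end of the proof

The last case rests on the following theorem of Kawamata [Kaw, Theorem 8.3]. Let $Y$ be a projective variety with canonical singularities and numerically trivial canonical class. Then its Albanese map $Y\to A$ has connected fibers and becomes a product after a finite étale base change.

**Proposition 7.1.** *If $X$ is a threefold with $\kappa(X)=0$, then $\mathfrak h^\circ(X)$ is admissible.*

*Proof.* If $H^{2,0}(X)=0$ there is nothing to prove. Otherwise, let $Y$ be the index-one cover of a minimal model of $X$. It is a cyclic cover with canonical singularities and trivial canonical sheaf. Its singularities are rational, so $H^2(Y,\mathcal O_Y)\neq0$. By Serre duality $H^1(Y,\mathcal O_Y)\neq0$. The Albanese variety $A$ of $Y$ thus has positive dimension.

Let $Y'$ be the pull-back of $Y\to A$ by multiplication by $n$. For a suitable $n$, Kawamata's theorem gives $Y'\cong F\times A$ over $A$.

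Every automorphism of $Y$ induces an affine automorphism of $A$. This lifts along multiplication by $n$, so the automorphism of $Y$ lifts to $Y'$. It follows that $\mathbb C(Y')/\mathbb C(X)$ is Galois. Its group $G$ acts on $Y'$ by automorphisms compatible with the projection to $A$.

The variety $F$ has dimension at most two, canonical singularities and trivial canonical sheaf. So there are two possibilities.

- $F$ is an abelian variety, possibly a point. Then $Y'$ is an abelian threefold, and Lemma 6.1(2) applies.
- The minimal resolution $Z$ of $F$ is a K3 surface, and $A$ is an elliptic curve. Birational automorphisms of $Z\otimes\mathbb C(A)$ are biregular and defined over $\mathbb C$. So $G$ acts diagonally on $Z\times A$, and Lemma 6.1(1) applies. ∎

*Proof of Theorem 3.2.* By Proposition 5.5, it is enough to prove that $\mathfrak h^\circ(X)$ is admissible. For this we may replace $X$ by any birational model. Under assumption (2), resolve the map, take its Stein factorization and apply Proposition 6.3(1). Under assumption (1), there are four cases.

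- If $\kappa(X)=-\infty$, the MRC quotient has dimension at most two. Apply Lemma 5.1(1).
- If $\kappa(X)=0$, apply Proposition 7.1.
- If $\kappa(X)=1$, apply Proposition 6.3(2) to the Iitaka fibration.
- If $\kappa(X)=2$, apply Proposition 6.2 to the Iitaka fibration. ∎

**Remark 7.2.** Assumption (2) allows $X$ to be of general type. It holds for every fibration in surfaces with $p_g=0$. It also holds if $h^{2,0}(X)\geq2$ and all holomorphic $2$-forms are proportional over $\mathbb C(X)$. Indeed, let $g$ be the ratio of two linearly independent forms. Since both are closed, $dg\wedge\omega=0$ for every holomorphic $2$-form $\omega$. So all these forms vanish on the general fiber of $g$.

## 8. An application to uniruled fourfolds

Theorem 1.2 follows from Theorem 1.1 and the next result.

**Theorem 8.1.** *Let $X$ be a uniruled fourfold, and let $Y$ be a smooth projective model of its MRC quotient. If $\dim Y=3$, assume that $\mathfrak h(Y)$ has a Murre decomposition. Then $\mathfrak h(X)$ has a Murre decomposition.*

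We need two lemmas. The first is the usual Krull–Schmidt exchange argument. The second is a known variant of the method of Bloch and Srinivas [BS], compare [V1].

**Lemma 8.2.** *Let $P$ be a finite sum of motives $\mathbb L^a$ and $\mathfrak h^1(Z)\mathbb L^a$ with $a\geq 0$. If $M\oplus P$ has a Murre decomposition, then so does $M$.*

*Proof.* By Poincaré reducibility, $P$ is a sum of motives whose endomorphism rings are division rings. By induction we may assume that $P$ is one of these.

Let $M\oplus P=\bigoplus N^i$ be a Murre decomposition. The identity of $P$ is the sum of the composites $P\to N^i\to P$. So one of them is invertible, say for $i=i_0$. Then $N^{i_0}\to P$ is a split epimorphism; let $N'$ be its kernel. Both $M$ and $N'\oplus\bigoplus_{i\ne i_0}N^i$ are complements of $P$, so they are isomorphic. Conditions (A), (B) and (D) pass from $N^{i_0}$ to $N'$. ∎

**Lemma 8.3.** *If $Q$ and $Q^\vee\mathbb L^2$ are effective, then $Q$ is a direct summand of the motive of a surface.*

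*Proof.* Suppose that $Q$ is a summand of $\mathfrak h(Z)$, with $Z$ of pure dimension $m>2$. Then $Q^\vee\mathbb L^m$ is a summand of $\mathfrak h(Z)$, and it is birationally zero. By (5.1), its projector is supported on $Z\times D$ for a divisor $D$. So $Q^\vee\mathbb L^m$ is a summand of $\mathfrak h(\widetilde D)\mathbb L$, where $\widetilde D$ is a resolution of $D$. Dualizing, $Q$ is a summand of $\mathfrak h(\widetilde D)$. We conclude by induction on $m$. ∎

*Proof of Theorem 8.1.* We now write $M^\dagger=M^\vee\mathbb L^4$. We will construct a split monomorphism
$$\alpha:W\longrightarrow\mathfrak h(X)\oplus P$$
with the following properties:

- $W$ has a Murre decomposition;
- $P$ is as in Lemma 8.2, and both $P\mathbb L^{-1}$ and $P^\dagger\mathbb L^{-1}$ are effective;
- $\alpha$ and $\alpha^\dagger$ are isomorphisms of birational motives.

This suffices. Indeed, let $Q$ be the cokernel of $\alpha$, so that $Q^\dagger$ is the kernel of $\alpha^\dagger$. Both are effective and birationally zero. Hence $Q=Q_0\mathbb L$, with $Q_0$ and $Q_0^\vee\mathbb L^2$ effective. By Lemmas 8.3 and 4.2, $Q$ has a Murre decomposition. So $\mathfrak h(X)\oplus P\cong W\oplus Q$ has one, and Lemma 8.2 concludes.

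*The case $\dim Y\le2$.* Put $N=\mathbf 1\oplus\mathfrak h^1(Y)\oplus t(Y)$. By Lemma 5.1(1) we have $N^\circ\cong\mathfrak h^\circ(X)$. Lift this isomorphism and its inverse to $a:N\to\mathfrak h(X)$ and $b:\mathfrak h(X)\to N$. Lemma 4.2 gives $ba=1$ and $a^\dagger a=0$.

Take $P=0$, $W=N\oplus N^\dagger$ and $\alpha=(a,b^\dagger)$. The composite of $\alpha$ with $(b,a^\dagger)$ is triangular with identities on the diagonal, so $\alpha$ is split. Since $N^\dagger$ is birationally zero, $\alpha$ and $\alpha^\dagger$ reduce birationally to the isomorphisms $a$ and $b$.

*The case $\dim Y=3$.* The MRC fibration is almost holomorphic [Ko2, IV.5]. So there is a divisor $D\subset Y$ such that it restricts to a proper morphism from an open subset of $X$ onto $Y\setminus D$. Let $\Gamma\subset X\times Y$ be the closure of its graph. Let $H$ be an ample class on $X$, of degree $d$ on the general fiber. Following Vial's construction for morphisms [V2], put $W=\mathfrak h(Y)\oplus\mathfrak h(Y)\mathbb L$ and
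$$a=(\Gamma^*,\,H\circ\Gamma^*):W\to\mathfrak h(X),\qquad b=(\Gamma_*\circ H,\,\Gamma_*):\mathfrak h(X)\to W.$$

Suppose that $(x,y)$ and $(x,y')$ lie in $\Gamma$, and that $y\notin D$. By properness, $x$ lies in the open subset above, so $y'=y$. The entries of $ba$ are therefore supported on $\Delta_Y\cup(D\times D)$. We obtain
$$ba=\begin{pmatrix}d+\gamma&*\\ \gamma'&d+\gamma\otimes\mathbb L\end{pmatrix},$$
where $\gamma$ and $\gamma'$ are cycles on $D\times D$ of dimension $3$ and $4$ respectively. The coefficient $d$ is read off from the action on $H^0(Y)$.

Let $\widetilde D$ be a resolution of $D$. The cycle $\gamma$ factors through a morphism $\mathfrak h(\widetilde D)\to\mathfrak h(\widetilde D)\mathbb L$, and $\gamma'$ through a morphism $\mathfrak h(\widetilde D)\to\mathfrak h(\widetilde D)\mathbb L^2$. By Lemma 4.2(2), both morphisms vanish on the first bracket of (2.1). So they factor through the second one,
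$$P_1=\mathbb L^{\oplus\rho}\oplus\mathfrak h^1(\widetilde D)\mathbb L\oplus\mathfrak h^0(\widetilde D)\mathbb L^2.$$

Put $P=P_1\oplus P_1\oplus P_1\mathbb L$, which has the required form. There are morphisms $w:W\to P$ and $v:P\to W$ such that
$$ba+vw=\begin{pmatrix}d&*\\0&d\end{pmatrix}.$$
This matrix is invertible, so $\alpha=(a,w)$ is a split monomorphism. Birationally, $\alpha$ reduces to $\Gamma^*$, which is an isomorphism by Lemma 5.1(1). Likewise $\alpha^\dagger$ reduces to $\Gamma_*\circ H$, which is $d$ times its inverse. ∎

## 9. The relative conjecture

In this section we prove Theorem 3.4, keeping its notation and assumptions. By assumption (2), a relative correspondence which vanishes on the generic fiber is a cycle of codimension at most one on each component of its supporting fiber product. We use this twice: through the Mordell–Weil theorem to lift idempotents, and through the Lefschetz $(1,1)$-theorem to construct cycles.

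Put $R=\mathrm{CH}_n(X\times_SX)$. By [CH], its action on $Rf_*\mathbb Q$ is given by the cycle class map and an isomorphism
$$H^{BM}_{2n}(X\times_SX)\cong\operatorname{End}(Rf_*\mathbb Q).\tag{9.1}$$
Both the algebra structure and (9.1) are compatible with restriction to open subsets of $S$.

Restriction to the generic fiber is a surjective homomorphism $R\to R_\eta=\operatorname{End}(\mathfrak h(X_\eta))$. Its kernel $I$ consists of the classes supported on $X_T\times_TX_T$ for some closed $T\subsetneq S$.

**Lemma 9.1.** *Every element of $I$ is algebraic over $\mathbb Q$.*

*Proof.* Let $x\in I$ be represented by a cycle on $V=X_T\times_TX_T$. Choose a finitely generated field $k_0\subset\mathbb C$ over which $f$, $T$ and this cycle are defined. Let $V_0$ be the resulting form of $V$ over $k_0$.

Over $k_0$, the relative correspondences vanishing above $S\setminus T$ form an ideal. By the localization sequence, this ideal is the image of $\mathrm{CH}_n(V_0)$. So all positive powers of $x$ lie in the image of $\mathrm{CH}_n(V_0)$.

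Now $\dim V_0\le n+1$. Hence $\mathrm{CH}_n(V_0)$ is spanned by the components of dimension $n$ and by the Picard groups of resolutions of the components of dimension $n+1$. The Picard group of a smooth variety over $k_0$ is finitely generated, by the theorems of Mordell–Weil–Néron and Néron–Severi applied to a smooth compactification. So the powers of $x$ span a finite-dimensional space. ∎

**Lemma 9.2.** *Let $\psi:R\to R'$ be a homomorphism of $\mathbb Q$-algebras whose kernel consists of algebraic elements. Then every finite family of orthogonal idempotents of $\psi(R)$ with sum $1$ lifts to such a family in $R$.*

*Proof.* Let $x$ be a preimage of the first idempotent. Then $x^2-x$ is algebraic, so $\mathbb Q[x]$ is a commutative Artinian ring. Idempotents lift along any quotient of such a ring. We thus get an idempotent lift $\pi\in\mathbb Q[x]$. Now continue in the algebra $(1-\pi)R(1-\pi)$, and at the last step take the unit of the remaining algebra. ∎

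**Lemma 9.3.** *For every $i$ and every $Z\ne S$, some element of $I$ acts as the identity on $P^i_Z$ and as zero on all the other $P^j_{Z'}$.*

*Proof.* By Saito [Sa1], the isomorphism (3.1) can be chosen in the derived category of mixed Hodge modules. Let $p$ be the resulting projector onto $P^i_Z[-i]$. The isomorphism (9.1) is built from adjunctions and base change, which exist for mixed Hodge modules. So $p$ is a Hodge class of type $(-n,-n)$ in $W_{-2n}H^{BM}_{2n}(X\times_SX)$.

The rest of the argument is the one used by Jannsen for the Hodge conjecture on singular varieties [J1, §7]. The class $p$ vanishes above $S\setminus Z$. So it comes from $H^{BM}_{2n}(V)$, where $V=X_Z\times_ZX_Z$. By strictness of the weight filtration, it comes from the lowest weight part $W_{-2n}H^{BM}_{2n}(V)$. This is a quotient of $H_{2n}(\widetilde V)$, where $\widetilde V$ is a resolution of a projective compactification of $V$.

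Polarizable Hodge structures are semisimple, so $p$ comes from a Hodge class in $H_{2n}(\widetilde V)$. The components of $\widetilde V$ have dimension at most $n+1$. By the Lefschetz $(1,1)$-theorem, this class is algebraic. The image in $R$ of a cycle representing it is the required element. ∎

*Proof of Theorem 3.4.* Consider the homomorphism
$$\psi:R\longrightarrow R_\eta\times\prod_{i,\;Z\neq S}\operatorname{End}(P^i_Z),$$
where the product is over the finitely many nonzero $P^i_Z$ with $Z\ne S$. Its kernel is contained in $I$. By Lemma 9.1, it consists of algebraic elements.

Let $e_{i,Z}$ be the unit of the factor $\operatorname{End}(P^i_Z)$. Put $r=n-\dim S$, and let $\varpi_0,\dots,\varpi_{2r}\in R_\eta$ be a Chow–Künneth decomposition of $X_\eta$. The elements
$$(\varpi_{r+i},0)\quad(-r\le i\le r),\qquad(0,e_{i,Z})\quad(Z\ne S)$$
are orthogonal idempotents with sum $1$.

They all lie in $\psi(R)$. For those of the second kind, this is Lemma 9.3. It follows that $(1,0)\in\psi(R)$. Since $R\to R_\eta$ is surjective, those of the first kind lie in $\psi(R)$ too.

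By Lemma 9.2, they lift to orthogonal idempotents $\pi_{i,S}$ and $\pi_{i,Z}$ of $R$ summing to the diagonal. By construction these act as required on the $P^j_{Z'}$ with $Z'\ne S$.

For the summands with full support we argue as in [ACLS, Proposition 4.2]. The perverse sheaf $P^j_S$ is the intersection complex of the local system $R^{r+j}f_*\mathbb Q$ on a dense open subset of $S$. An endomorphism of it is thus determined by its effect on the geometric generic fiber. There $\pi_{i,S}$ acts as the Künneth projector of degree $r+i$, while $\pi_{i,Z}$ acts as zero for $Z\neq S$. ∎
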